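\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\begin{document}

\title[The Threshold for Generic Continuous Spectrum]{The Regularity Threshold for Generic Continuous Spectrum of Multi-Frequency Schr\"odinger Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a Diophantine shift on $\T^d$, $d\ge2$. We prove that a generic $C^1$ sampling function produces Schr\"odinger operators without eigenvalues for almost every phase, and that the same holds in the closure of the smooth functions in $C^\gamma$ for every $\gamma<2$. The exponent $2$ is sharp: for every $\gamma>2$ there is an open set of sampling functions for which almost every operator has eigenvalues. Gordon's lemma does not apply to generic differentiable potentials. We replace it by a construction that puts an eigenvalue branch in exact resonance with one of its own translates.
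\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the family of quasi-periodic operators
\begin{equation}\label{oper}
(H_\omega\psi)(n)=\psi(n+1)+\psi(n-1)+f(\omega+n\alpha)\psi(n)
\end{equation}
on $\ell^2(\Z)$, with phase $\omega\in\T^d=\R^d/\Z^d$ and sampling function $f:\T^d\to\R$. The frequency $\alpha$ is fixed once and for all. It is Diophantine: for some $c,\tau>0$ we have $\dist(k\cdot\alpha,\Z)\ge c|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$.

The two ends of the regularity scale behave in opposite ways. For large analytic $f$ and typical frequency, the spectrum is pure point by work of Bourgain and Goldstein \cite{b,bg}; see also \cite{cs,kl} for several frequencies. Localization at a fixed Diophantine frequency is known at large coupling for cosine-like $C^2$ functions on the circle \cite{fv,fsw,si} and in analytic or Gevrey settings \cite{csz,e}. On the other hand, Boshernitzan and Damanik \cite{bd} proved that for generic $f\in C(\T^d)$, almost every $H_\omega$ has no eigenvalues. They concluded that localization requires some regularity of $f$, which raises the question of how much.

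Later work on generic absence of eigenvalues concerns the uniform topology. Han and Yang \cite{hy} treated higher-dimensional lattices, and Avila and Damanik refer in \cite{ad2} to a general theorem of theirs on generic continuity. For regular $f$, the classical obstructions to point spectrum need a Liouville frequency \cite{as,g} or a null set of phases \cite{js}. Chan, Goldstein, and Schlag \cite{cgs} studied H\"older functions on $\T^2$ with positive Lyapunov exponents. For typical frequency they proved exponential decay of generalized eigenfunctions off a null set of energies, and they asked whether this null set can carry the spectral measures.

We show that for $d\ge2$, continuous spectrum remains generic up to two derivatives and no further.

\begin{definition}
For $\gamma>0$, let $c^\gamma(\T^d)$ be the closure of $C^\infty(\T^d)$ in $C^\gamma(\T^d)$. Thus $c^\gamma=C^\gamma$ if $\gamma$ is an integer, and $c^\gamma$ is the little H\"older space otherwise.
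\end{definition}

\begin{theorem}\label{main1}
Let $d\ge2$, let $\alpha\in\T^d$ be Diophantine, and let $0<\gamma<2$. For every $f$ in a residual subset of $c^\gamma(\T^d)$, the operator $H_\omega$ has no eigenvalues for Lebesgue almost every $\omega$. In particular, this holds for generic $f\in C^1(\T^d)$.
\end{theorem}

The size of $f$ is unrestricted. Hence multi-frequency localization, however strong the coupling, is destroyed completely by perturbations that are arbitrarily small in $C^\gamma$, $\gamma<2$. No open condition on $f$ and its gradient can ensure almost sure point spectrum at a given frequency. The method of \cite{bd} cannot give this result, since a generic $C^1$ function produces no Gordon potential at any phase (Proposition~\ref{nogordon}).

Above two derivatives, point spectrum becomes stable.

\begin{theorem}\label{main2}
Let $d\ge1$, let $\alpha\in\T^d$ be Diophantine, and let $\gamma>2$. Suppose that $F\in C^\gamma(\T^d)$ attains its maximum at a single point, where its Hessian is invertible. Then there are a $C^\gamma$ neighborhood $\mathcal U$ of $F$ and $\lambda_0>0$ such that for all $f\in\mathcal U$ and $\lambda\ge\lambda_0$, the operator with sampling function $\lambda f$ has eigenvalues for Lebesgue almost every $\omega$.
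\end{theorem}

No frequencies are removed here. We know of no earlier result giving almost sure point spectrum, at a fixed frequency, for an open set of finitely smooth functions of several variables. Together, the two theorems say that \emph{for $d\ge2$ and $\gamma\ne2$, almost sure absence of eigenvalues is generic in $c^\gamma(\T^d)$ if and only if $\gamma<2$.}

Here is why the exponent is $2$. Think of an eigenvalue whose eigenfunction sits near the origin as a smooth function $E(\omega)$. On a cube of side $h$ it is within $O(h^2)$ of an affine function, and removing the difference costs $h^{2-\gamma}$ in $C^\gamma$. An affine function of at least two variables is constant in some direction, and some multiple $n\alpha$ nearly points in that direction. For $\gamma<2$ we can therefore arrange $E(\omega+n\alpha)=E(\omega)$ for a definite fraction of the phases. The sites $0$ and $n$ then form a resonant double well, and no eigenfunction can stay in just one well. For $\gamma>2$ the curvature of $E$ cannot be removed. Moreover, two branches that agree on a small cube to order higher than two usually agree on a larger cube. Such coincidences can thus be traced back to the initial scale, where there are none.

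Several tools are borrowed. Estimating determinants through eigenvalues, at the price of removing energies, is in the spirit of \cite{cgs}. Random multiscale variations of $f$ appear in \cite{ch,chu}; we combine them with Wegner's argument \cite{w} and Kaufman's $L^2$ method \cite{ka}. The double well computation is related to the one in \cite{js}. The proof of Theorem~\ref{main2} follows eigenvalue branches through scales as in \cite{fsw,si} and uses semi-algebraic sets as in \cite{b}.

Section~\ref{secdet} contains preliminaries. Theorems~\ref{main1} and \ref{main2} are proved in Sections~\ref{secabs} and \ref{secpp}, which are independent of each other. Section~\ref{secfrc} discusses the scope of the results.

\section{Determinants and the Density of States}\label{secdet}

For $x\in\T^d$, let $|x|$ be its distance to $0$. It is standard that the Diophantine condition provides an integer $b\ge2$ such that, for all large $N$,
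\begin{equation}\label{dio}
|n\alpha|\ge N^{-b}\ \text{ for }0<|n|\le N,\qquad
\{n\alpha\}_{n=1}^N\text{ is }N^{-1/b}\text{-dense in }\T^d.
\end{equation}

In this section we allow a factor $\varepsilon\in(0,1]$ in front of $\psi(n+1)+\psi(n-1)$ in \eqref{oper}. Let $H_{\omega,I}$ be the restriction of $H_\omega$ to a finite set $I\subset\Z$. Let $\mu_\omega$ be the spectral measure of $\delta_0$, let $k=\int\mu_\omega\,d\omega$ be the density of states measure, and put
$$
L(z)=L_f(z)=\int\log|z-x|\,dk(x).
$$
For $\varepsilon=1$ this is the Lyapunov exponent, by the Thouless formula, and so it is non-negative. The function $L(E+iy)$ increases with $y\ge0$, and
\begin{equation}\label{area}
\int_\R\big(L(E+iy)-L(E)\big)\,dE=\pi y.
\end{equation}
Both facts hold for the logarithmic potential of any compactly supported probability measure on $\R$. Since $k$ is the limit of the normalized eigenvalue counting measures, the min-max principle gives
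\begin{equation}\label{Llip}
|L_f(E+iy)-L_{\tilde f}(\tilde E+iy)|\le\big(\|f-\tilde f\|_\infty+|E-\tilde E|\big)/y.
\end{equation}

\begin{lemma}\label{detlem}
Let $I$ be an interval with $N$ sites, $0<y\le1$, and $N\ge y^{-4b}$. For all $\omega$ and all $E\in\R$,
\begin{equation}\label{det1}
\big|N^{-1}\log|\det(H_{\omega,I}-E-iy)|-L(E+iy)\big|\le Cy.
\end{equation}
If also $\dist(E,\spec H_{\omega,I})\ge\eta$, where $0<\eta\le\frac12$, then
\begin{equation}\label{det2}
\frac{\log|\det(H_{\omega,I}-E)|}{N}\ge L(E+iy)-C\big(y+L(E+2iy)-L(E+iy)\big)\log\frac1\eta.
\end{equation}
The constant depends only on $\alpha$ and on an upper bound for $\|f\|_{C^1}$.
\end{lemma}

\begin{proof}
Let $L_N(\omega)$ be the normalized logarithm in \eqref{det1}. The function $x\mapsto\log|x-E-iy|$ is $y^{-1}$-Lipschitz, so $L_N$ is $C/y$-Lipschitz in $\omega$. By Lidskii's inequality, a perturbation of trace norm $t$ changes $L_N$ by at most $t/(Ny)$. After a cyclic relabeling of the sites, $H_{\omega+j\alpha,I}$ and $H_{\omega,I}$ differ by $O(j)$ in trace norm. Using this for $j\le\sqrt N$, together with \eqref{dio}, we see that the oscillation of $L_N$ is at most $CN^{-1/(2b)}/y\le Cy$. Cutting a very long interval into blocks of length $N$ gives $|\int L_N-L(E+iy)|\le C/(Ny)$. This proves \eqref{det1}, and the same proof works with $2y$ in place of $y$.

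For $|x|\ge\eta$ we have
$$
\log\frac{x^2+y^2}{x^2}\le C\log\frac1\eta\cdot\log\frac{x^2+4y^2}{x^2+y^2},
$$
as one checks separately for $|x|\le y$ and $|x|\ge y$. Summing over the eigenvalues $x$ of $H_{\omega,I}-E$ gives \eqref{det2}.
\end{proof}

We also need a theorem of Kotani \cite{k}; see \cite{d} for the discrete case.

\begin{theorem}[Kotani 1997]\label{kotani}
Let $\varepsilon=1$. For Lebesgue almost every $E$ with $L(E)=0$, the density of the absolutely continuous part of $k$ at $E$ is the average over $\omega$ of the densities of the absolutely continuous parts of $\mu_\omega$.
\end{theorem}

Consequently, an absolutely continuous measure that is dominated by a multiple of $\int\mu_\omega^{\rm pp}\,d\omega$ gives no weight to $\{L=0\}$.

\section{Resonant Translations and Absence of Eigenvalues}\label{secabs}

Here we prove Theorem~\ref{main1}; thus $\varepsilon=1$ and $d\ge2$. All vectors are real.

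\subsection{Reduction to a Single Profile}

Let $\varphi:\Z\to\mathbb Q$ be supported in $[-R,R]$, with $\varphi(0)=1$. Put $K=\|\varphi\|+1$ and $\rho=1/(100K)$. Let $B\subset\T^d$ be a closed ball with rational center and radius whose double $B^*$ is disjoint from $B^*+n\alpha$ for $0<|n|\le R$. If $u,u'\in\ell^2(\Z)$ are within $3\rho$ of $\varphi$ and $\omega\in B^*$, then
\begin{equation}\label{close}
\|u\|\le K,\qquad\langle u,u'\rangle\ge\frac12,\qquad
\sum_{n\ne0,\ \omega+n\alpha\in B^*}|u(n)u'(n)|\le9\rho^2<\frac1{1000K^2}.
\end{equation}

Let $S(f)$ be the set of $\omega\in B$ for which $H_\omega$ has an eigenfunction $u$ with $u(0)=1$ and $\|u-\varphi\|\le\rho$. By \eqref{close}, the corresponding eigenvalue $E_f(\omega)$ is unique. Taking weak limits of eigenfunctions shows that $\{(f,\omega):\omega\in S(f)\}$ is closed in $C(\T^d)\times B$, and that $E_f(\omega)$ is continuous on it. So $S(f)$ is compact, and each of its neighborhoods contains $S(\tilde f)$ when $\|\tilde f-f\|_\infty$ is small. In particular, $\Leb S(f)$ is upper semicontinuous on $C(\T^d)$.

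\begin{prop}\label{denseprop}
If $1<\gamma<2$ and $t>0$, then $\{f\in c^\gamma:\Leb S(f)<t\}$ is dense in $c^\gamma$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{main1}]
Since $c^\gamma$ embeds densely in $c^{\gamma'}$ for $\gamma'<\gamma$, the proposition extends to $0<\gamma<2$. The sets in question are open. Hence, for $f$ in a residual set, $S(f)$ is a null set for each of the countably many pairs $(\varphi,B)$. If $H_\omega$ has an eigenfunction, and this function does not vanish at $n$, then $\omega+n\alpha\in S(f)$ for one of these pairs. So the phases with an eigenvalue form a null set.
\end{proof}

From now on $\varphi$, $B$, and $\gamma\in(1,2)$ are fixed, and so is a number $\sigma$ with $\max\{\gamma,3/2\}<\sigma<2$. Recall that $C^{1,1}\subset c^\gamma$ and that, for $r\le1$,
\begin{equation}\label{interp}
\|g\|_\infty\le Mr^2,\quad\|\nabla^2g\|_\infty\le M\quad\Longrightarrow\quad
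\|\nabla g\|_\infty\le CMr,\quad\|g\|_{C^\gamma}\le CMr^{2-\gamma}.
\end{equation}

\subsection{Prescribing a Finite-Volume Eigenvalue}

Consider data $(f,\omega,E,\Lambda)$, where $\Lambda\supset[-1,1]$ is a finite interval, and write $V(n)=f(\omega+n\alpha)$. Whenever the inverse exists, set
$$
G=(H_{\omega,\Lambda\setminus\{0\}}-E)^{-1},\qquad u=\delta_0-G(\delta_1+\delta_{-1}),\qquad D=E-V(0)-u(1)-u(-1).
$$
Then $(H_{\omega,\Lambda}-E)u=-D\delta_0$, so $D=0$ means that $u$ is an eigenvector. We have
\begin{equation}\label{deriv}
\partial_ED=\|u\|^2,\qquad\partial_{V(n)}D=-u(n)^2.
\end{equation}
The second derivative of $D$ in $(E,V)$, taken with the supremum norm, is bounded by $C\|G\|\|u\|^2$. If $E$ and $V$ change by at most $t\le1/(4\|G\|)$, then $\|G\|$ at most doubles and $u$ changes by at most $4t\|G\|\|u\|$. If $N$ is the right endpoint of $\Lambda$, Cramer's rule gives
\begin{equation}\label{cramer}
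|u(N)|=|\det(H_{\omega,[1,N]}-E)|^{-1},
\end{equation}
and similarly on the left. A subscript $\ell$ will refer to $\Lambda=[-\ell,\ell]$. For $\Lambda\supset[-\ell-1,\ell+1]$,
\begin{equation}\label{enlarge}
u-u_\ell=-G\big(u_\ell(\ell)\delta_{\ell+1}+u_\ell(-\ell)\delta_{-\ell-1}\big),\qquad|D-D_\ell|\le2\|u-u_\ell\|.
\end{equation}

The next lemma makes an approximate eigenvalue $T(\omega)$ exact for many phases at once.

\begin{lemma}\label{tune}
For every $M\ge1$ there are $c_1,C_1>0$, depending only on $M,K,d$, with the following property. Let $0<\eta\le1$ and $0<r\le c_1\eta$. Let $A$ be a compact set whose $r$-neighborhood $A_r$ lies in $B^*$. Let $f\in C^{1,1}(\T^d)$, let $T:A_r\to\R$ be locally $C^{1,1}$, and assume
$$
|\nabla f|,|\nabla T|\le M,\qquad|\nabla^2f|,|\nabla^2T|\le M/\eta.
$$
Let $\Lambda(\omega)$ be locally constant on $A_r$, and assume that for all $\omega\in A_r$ the data $(f,\omega,T(\omega),\Lambda(\omega))$ obey
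$$
\|G\|\le1/\eta,\qquad\|u-\varphi\|\le2\rho,\qquad|D|\le Mr^2/\eta.
$$
Then there is $g\in C^{1,1}$, supported in $A_r$, with $\|\nabla^jg\|_\infty\le C_1r^{2-j}/\eta$ for $j=0,1,2$, such that for all $\omega\in A$ the data $(f+g,\omega,T(\omega),\Lambda(\omega))$ obey $D=0$ and $\|u-\varphi\|\le3\rho$.

The map $T\mapsto g$ can be chosen continuous in the supremum norm and such that, whenever $\|T-\tilde T\|_\infty\le c_1\eta$,
\begin{equation}\label{slow}
|g-\tilde g|\le\tfrac12\|T-\tilde T\|_\infty\quad\text{outside the set }\{T\ne\tilde T\}.
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth $\chi:\T^d\to[0,1]$ that equals $1$ on $A$, is supported in $A_{r/2}$, and obeys $|\nabla^j\chi|\le Cr^{-j}$ for $j\le2$. Let $\mathcal K$ consist of all $g\in C^{1,1}$ with
$$
\supp g\subset\supp\chi,\qquad\|g\|_\infty\le2Mr^2/\eta,\qquad\|\nabla^2g\|_\infty\le C_2/\eta.
$$
This set is convex and uniformly closed. We will choose $C_2$ large and then $c_1$ small. For $g\in\mathcal K$ we then have $\|\nabla g\|_\infty\le1$, and the data with $f+g$ obey $\|G\|\le2/\eta$ and $\|u-\varphi\|\le3\rho$. On $A_r$ define
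$$
\Phi_g(\omega)=g(\omega)+D(f+g,\omega,T(\omega),\Lambda(\omega)).
$$
The dependence on the value $g(\omega)$ cancels. So \eqref{close} and \eqref{deriv} give
$$
|\Phi_g-\Phi_{g'}|\le9\rho^2\|g-g'\|_\infty,\qquad|\Phi_g|\le2Mr^2/\eta,\qquad|\nabla^2\Phi_g|\le(9\rho^2C_2+C)/\eta,
$$
where the last bound is the chain rule and $C$ is independent of $C_2$. On $\supp\chi$, Taylor's formula gives $|\nabla\Phi_g|\le2(tr)^{-1}\sup|\Phi_g|+tr\sup|\nabla^2\Phi_g|$ for $0<t\le1/2$. Taking $t$ small in terms of $d$, we get
$$
|\nabla^2(\chi\Phi_g)|\le2\sup|\nabla^2\Phi_g|+Cr^{-2}\sup|\Phi_g|\le(18\rho^2C_2+C)/\eta.
$$
For large $C_2$, the map $g\mapsto\chi\Phi_g$ is therefore a contraction of $\mathcal K$ in the supremum norm. Its fixed point has $D=0$ on $A$.

For two functions $T,\tilde T$ as in the statement, \eqref{deriv} yields the pointwise bound $|g-\tilde g|\le K^2\chi|T-\tilde T|+9\rho^2\|g-\tilde g\|_\infty$. This gives first $\|g-\tilde g\|_\infty\le2K^2\|T-\tilde T\|_\infty$ and then \eqref{slow}.
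\end{proof}

\subsection{A Good Starting Point}

Fix a smooth $\beta:\R^d\to[0,1]$ that equals $1$ on $[-\frac12,\frac12]^d$ and is supported in $(-1,1)^d$. For small dyadic $s$ and $x\in s\Z^d/\Z^d$, put $\beta_{s,x}(\omega)=\beta((\omega-x)/s)$.

\begin{lemma}\label{start}
Every non-empty open set $U\subset c^\gamma$ contains a function
\begin{equation}\label{series}
f_0=f+\sum_{s\le s_0\ \mathrm{dyadic}}s^\sigma\sum_x\xi_{s,x}\beta_{s,x},\qquad f\in C^\infty,\quad0\le\xi_{s,x}\le1,
\end{equation}
with the following properties. The image $\nu$ of Lebesgue measure on $S(f_0)$ under $E=E_{f_0}$ is absolutely continuous. For almost every $\omega\in S(f_0)$ there is $a>0$ such that $L(E(\omega))\ge a$ and, for all large $\ell$, the data $(f_0,\omega,E(\omega))$ obey
\begin{equation}\label{good}
\|G_\ell\|\le\ell^{2b+3},\qquad|u_\ell(\pm\ell)|,\ |D_\ell|\le e^{-a\ell},\qquad\|u_\ell-\varphi\|\le\rho+e^{-a\ell}.
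\end{equation}
\end{lemma}

\begin{proof}
Take a smooth $f\in U$. Let the $\xi_{s,x}$ be independent and uniform on $[0,1]$ when $\supp\beta_{s,x}$ meets $B$, and zero otherwise. For small $s_0$, the series is supported in $B^*$ and $f_0\in U$ for every outcome.

Suppose one coefficient increases by $t$, and $\omega$ lies in $S$ both before and after, with eigenpairs $(E,u)$ and $(E',u')$. Then
$$
(E'-E)\langle u,u'\rangle=ts^\sigma\sum_n\beta_{s,x}(\omega+n\alpha)u(n)u'(n).
$$
By \eqref{close}, $E'-E\ge0.9\,ts^\sigma/K^2$ if $\beta_{s,x}(\omega)=1$, whereas $|E'-E|\le0.1\,ts^\sigma/K^2$ if $\beta_{s,x}(\omega)=0$.

Given $\omega\ne\omega'$ in $B$, choose a bump with $s\asymp|\omega-\omega'|$ that equals $1$ at $\omega$ and $0$ at $\omega'$. Conditioning on all other coefficients gives
$$
\mathbb P\big(\omega,\omega'\in S(f_0),\ |E(\omega)-E(\omega')|\le t\big)\le Ct|\omega-\omega'|^{-\sigma}.
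$$
As $\sigma<2\le d$, the right side is integrable in $(\omega,\omega')$. Hence $\mathbb E\|\nu*t^{-1}1_{[0,t]}\|_2^2\le C$ for all $t>0$. By Fatou's lemma, $\nu$ almost surely has an $L^2$ density.

Next, by \eqref{dio}, there is a bump with $s\asymp\ell^{-b}$ that equals $1$ at $\omega$ and vanishes at $\omega+n\alpha$ for $0<|n|\le\ell$. Its coefficient does not affect $H_{\omega,[-\ell,\ell]\setminus\{0\}}$. So the probability that $\omega\in S(f_0)$ and $\|G_\ell\|>\ell^{2b+3}$ is at most $C\ell\cdot\ell^{-2b-3}s^{-\sigma}\le C\ell^{-2}$. By Borel--Cantelli and Fubini, we can fix an outcome for which $\nu$ is absolutely continuous and the first bound in \eqref{good} holds for almost every $\omega\in S(f_0)$ and all large $\ell$.

Since $\mu_\omega(\{E(\omega)\})\ge K^{-2}$, Theorem~\ref{kotani} shows that $L>0$ holds $\nu$-almost everywhere. Also $L(E+2iy)-L(E+iy)=O(y)$ for Lebesgue almost every $E$, because $\partial_yL$ is $\pi$ times the Poisson integral of $k$. Thus \eqref{det2} with $y=\ell^{-1/(4b)}$ and \eqref{cramer} show that $u_\ell(\pm\ell)$ decays exponentially for almost every $\omega\in S(f_0)$.

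By \eqref{enlarge}, $u_\ell$ converges exponentially fast in $\ell^2$. The limit equals $1$ at the origin and solves the eigenvalue equation at all other sites. Solutions that are square summable on a half-line are unique up to a factor, so the limit is the eigenfunction defining $S(f_0)$. The remaining bounds follow.
\end{proof}

\subsection{Creating the Resonances}

\begin{proof}[Proof of Proposition~\ref{denseprop}]
Let $c_d$ be the volume of a ball of radius $1/20$ in $\R^d$. If the proposition fails, then $\Leb S$ has a positive infimum $m$ on some non-empty open set $U\subset c^\gamma$. By upper semicontinuity we may shrink $U$ so that
\begin{equation}\label{pinch}
m\le\Leb S(f)<(1+c_d/4)m\qquad\text{for all }f\in U.
\end{equation}
Take $f_0\in U$ from Lemma~\ref{start}. Choose $S'\subset S(f_0)$ with $\Leb S'\ge m/2$ on which the conclusions of that lemma hold with a common $a$ and a common lower bound for $\ell$.

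We now let a dyadic number $h$ tend to zero; constants may depend on $f_0$ and $S'$ but not on $h$. Put
$$
\eta=h^{2-\sigma},\qquad\ell=\lfloor(2\eta)^{-1/(2b+3)}\rfloor,\qquad N=h^{-3b}.
$$
Then $h\ell/\eta\to0$, and $e^{-a\ell}$ is smaller than every power of $h$. If $\omega_0\in S'$, then all data $(f,\omega,E)$ within uniform distance $O(h)$ of $(f_0,\omega_0,E(\omega_0))$ obey
\begin{equation}\label{stable}
\|G_\ell\|\le1/\eta,\qquad\|u_\ell-\varphi\|\le3\rho/2,\qquad|u_\ell(\pm\ell)|\le2e^{-a\ell}.
\end{equation}
For the last bound, note that each of the $\ell$ eigenvalues in the determinant \eqref{cramer} changes by a factor $1+O(h/\eta)$.

\smallskip\noindent\emph{Step 1: Affine approximation.}
Let $f_1$ be obtained from \eqref{series} by dropping the terms with $s<h$. Then $f_1\to f_0$ in $c^\gamma$, and
$$
\|f_1-f_0\|_\infty\le Ch^\sigma,\qquad\|\nabla f_1\|_\infty\le C,\qquad\|\nabla^2f_1\|_\infty\le C/\eta.
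$$
In this step $D(\omega,E)$ means $D_\ell(f_1,\omega,E)$. By \eqref{good}, $|D(\omega,E(\omega))|\le Ch^\sigma$ on $S'$.

Let $P$ range over the grid cubes of side $h$ that meet $S'$, and pick $\omega_P\in P\cap S'$. The vector $-\nabla_\omega D/\partial_ED$ at $(\omega_P,E(\omega_P))$ is bounded. Choose $p_P$ within $h^{\sigma-1}$ of it, with $|p_P|\ge h^{\sigma-1}$, and put
$$
T_P(\omega)=E(\omega_P)+p_P\cdot(\omega-\omega_P).
$$
At $\omega_P$, the function $D(\omega,T_P(\omega))$ has size $O(h^\sigma)$ and gradient $O(h^{\sigma-1})$. Its second derivative on $P$ is $O(1/\eta)$. Hence
\begin{equation}\label{affine}
|D(\omega,T_P(\omega))|\le Ch^\sigma\ \text{ on }P,\qquad|T_P-E|\le Ch^\sigma\ \text{ on }P\cap S'.
\end{equation}
To get the second bound, observe that $E$ is Lipschitz on $S(f_0)$, since any two of the eigenfunctions have inner product at least $1/2$. So \eqref{stable} applies at all energies between $E(\omega)$ and $T_P(\omega)$, and $\partial_ED\ge1$ there.

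\smallskip\noindent\emph{Step 2: Resonance in short boxes.}
Because $d\ge2$, there is a vector of length $h/4$ orthogonal to $p_P$. By \eqref{dio}, there is a vector $v_P$ within $h^2$ of it such that
$$
v_P=n_P\alpha\bmod\Z^d,\qquad h^{-2b}\le n_P\le2h^{-2b}.
$$
In particular $|p_P\cdot v_P|\le Ch^2$. Let $B_P$ be the closed ball of radius $r=h/20$ about the center of $P$, and let $A$ be the union of all $B_P$ and $B_P+v_P$. The $r$-neighborhoods of these balls are disjoint and lie in the respective cubes.

Choose a dyadic $s\asymp N^{-b}$ with $2\sqrt d\,s<(2N)^{-b}$. Let $\zeta=s^2\sum_x\xi_x\beta_{s,x}$, with new independent coefficients that are uniform on $[0,1]$. For $\omega$ in the $r$-neighborhood of $B_P$, define
\begin{equation}\label{target}
T(\omega)=T(\omega+v_P)=T_P(\omega)+\zeta(\omega).
\end{equation}
Then $|T-T_P|\le Ch^2$ on $A_r\cap P$, and $T$ has bounded first and second derivatives. By \eqref{stable} and \eqref{affine}, Lemma~\ref{tune} applies to $f_1$ and $T$ with $\Lambda=[-\ell,\ell]$. It gives $f_2=f_1+g$, with $\|\nabla^jg\|_\infty\le Ch^{\sigma-j}$, such that
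\begin{equation}\label{short}
D_\ell(f_2,\omega,T(\omega))=0\qquad\text{for }\omega\in A.
\end{equation}
By \eqref{interp}, $f_2\to f_0$ in $c^\gamma$, uniformly in the coefficients $\xi_x$.

\smallskip\noindent\emph{Step 3: Control of long boxes.}
Operators in this step are formed with $f_2$. For $\omega\in B_P$, write $n=n_P$ and $J=[-N,n+N]\setminus\{0,n\}$. Choose $x$ with $\beta_{s,x}(\omega)=1$ and increase $\xi_x$ by $t$. Then $T(\omega)$ increases by $s^2t$. The function $T$ changes by at most $s^2t$, and only on $\supp\beta_{s,x}$ and its translate by $n\alpha$. By \eqref{dio}, neither set contains a point $\omega+j\alpha$ with $j\in J$. So \eqref{slow} shows that each ordered eigenvalue of $H_{\omega,J}$ changes by at most $s^2t/2$. With $\eta'=hs^2/N$, it follows that
\begin{equation}\label{gap}
\dist(T(\omega),\spec H_{\omega,J})\ge2\eta'
\end{equation}
fails with probability $O(h)$. We fix an outcome for which \eqref{gap} fails only on a subset of $\bigcup B_P$ of measure $O(h)$. Note that $\eta'$ is comparable to a power of $h$.

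Put $y=h^{1/2}$ and
$$
Y=\{E:L_{f_2}(E+2iy)-L_{f_2}(E+iy)>h^{1/4}\}.
$$
By \eqref{area}, $\Leb Y\le\pi h^{1/4}$. By \eqref{affine} and $|p_P|h\ge h^\sigma$, there is an interval $I_P$ of length $C|p_P|h$ containing both $T(B_P)$ and $E(P\cap S')$. Discard $P$ if $\Leb(Y\cap I_P)>h^{1/8}\Leb I_P$. A finite union of intervals has a subcover of multiplicity two, so the discarded intervals cover a set of measure $O(h^{1/8})$. Since $\nu$ is absolutely continuous, the discarded cubes contain only measure $o(1)$ of $S'$. The remaining cubes thus have total measure at least $m/2-o(1)$. In each of them, the derivative of $T$ in the direction of $p_P$ is at least $|p_P|/2$, so $T$ maps only a fraction $O(h^{1/8})$ of $B_P$ into $Y$.

We can therefore choose a compact set $A'\subset\bigcup B_P$, at distance at least $h^2$ from the boundaries of these balls, such that
\begin{equation}\label{Aprime}
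\Leb A'\ge c_dm/3,
\end{equation}
and such that \eqref{gap} and $T(\omega)\notin Y$ hold on $A'$. By \eqref{Llip},
$$
L_{f_2}(T(\omega)+iy)\ge L_{f_0}(E(\omega_P))-Ch/y\ge a-o(1).
$$
Hence \eqref{det2} gives, for $\omega\in A'$,
\begin{equation}\label{bigdet}
|\det(H_{\omega,I}-T(\omega))|\ge2e^{aN/2}\qquad\text{for }I=[-N,-1],\ [n+1,n+N].
\end{equation}

\smallskip\noindent\emph{Step 4: Resonance in long boxes.}
Let $A''$ be the union of the sets $A'\cap B_P$ and $(A'\cap B_P)+v_P$. Near the first set put $\Lambda=[-N,n_P-1]$, and near the second put $\Lambda=[-n_P+1,N]$. Let $r'=e^{-a\ell/2}$. The $r'$-neighborhood of $A''$ lies in $A$. On it, \eqref{gap} gives $\|G\|\le1/\eta'$ for the data $(f_2,\omega,T(\omega),\Lambda)$. Then \eqref{enlarge}, \eqref{stable}, and \eqref{short} give
$$
\|u-\varphi\|\le2\rho,\qquad|D|\le C(r')^2/\eta'.
$$
A second application of Lemma~\ref{tune} produces $f_3$ for which $D=0$ on $A''$ with these long intervals. We have $\|f_3-f_2\|_{C^\gamma}\le C(r')^{2-\gamma}/\eta'$, which is smaller than every power of $h$. So $f_3\in U$ for small $h$. By \eqref{gap}, the bound \eqref{bigdet} survives for $f_3$ without the factor $2$.

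\smallskip\noindent\emph{Step 5: The set $A'$ is disjoint from $S(f_3)$.}
Let $\omega\in A'\cap B_P$, $n=n_P$, and $T=T(\omega)=T(\omega+n\alpha)$. Form $H_\omega$ with $f_3$. Step 4 provides eigenvectors $u$ of $H_{\omega,[-N,n-1]}$ and $w$ of $H_{\omega,[1,n+N]}$, both with eigenvalue $T$. They obey $u(0)=w(n)=1$, and both $u$ and $w(\cdot+n)$ are within $3\rho$ of $\varphi$. By symmetry of the resolvent,
$$
u(n-1)=w(1)=-(H_{\omega,[1,n-1]}-T)^{-1}(1,n-1)=:t,
$$
and Cramer's rule gives $|t|\ge C^{-n}$. By \eqref{cramer} and \eqref{bigdet},
$$
(H_\omega-T)u=t\delta_n+O(e^{-aN/2}),\qquad(H_\omega-T)w=t\delta_0+O(e^{-aN/2}).
$$
Suppose that $H_\omega\psi=E'\psi$, with $\psi(0)=1$ and $\|\psi-\varphi\|\le\rho$. Pair both equations with $\psi$ and eliminate $E'-T$. The result is
$$
t\big(\langle\psi,u\rangle-\psi(n)\langle\psi,w\rangle\big)=O(e^{-aN/2}).
$$
Here $\langle\psi,u\rangle\ge1/2$. Since $n>2R$, we also have $|\psi(n)|\le\rho$ and $|\langle\psi,w\rangle|\le4\rho K<1$. Thus $C^{-n}=O(e^{-aN/2})$, which is impossible because $N/n\to\infty$.

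For small $h$, the disjoint sets $A'$ and $S(f_3)$ both lie in any prescribed neighborhood of the compact set $S(f_0)$. By \eqref{pinch} and \eqref{Aprime},
$$
\Leb S(f_3)\le(1+c_d/4)m-c_dm/3+o(1)<m.
$$
This contradicts \eqref{pinch}.
\end{proof}

\section{Curvature and Stable Point Spectrum}\label{secpp}

We turn to Theorem~\ref{main2}. We may assume $2<\gamma\le5/2$, and we fix $\kappa>0$ with $\gamma':=2+3\kappa<\gamma$. After division by $\lambda$, the operator has potential $f(\omega+n\alpha)$ and hopping $\varepsilon=1/\lambda$. Constants in this section are uniform in $\varepsilon\le1$ and in $f\in\mathcal U$, where $\mathcal U$ is a small $C^\gamma$ ball about $F$.

\subsection{Transversality and Quadratic Approximation}

\begin{lemma}\label{trans}
There are a cube $Q_0\subset\T^d$ of dyadic side length and a $C^2$ neighborhood of $F$ such that every function $E$ in this neighborhood obeys
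\begin{align}
\Leb\{\omega\in Q_0:E(\omega)\in Y\}&\le C\Leb Y,\label{T0}\\
\Leb\{\omega\in Q:|E(\omega+w)-E(\omega)|\le t\}&\le Ctr^{d-1}/|w|\label{T1}
\end{align}
for all Borel sets $Y\subset\R$, all cubes $Q\subset Q_0$ of side $r$, all $w\in\T^d\setminus\{0\}$, and all $t>0$.
\end{lemma}

\begin{proof}
Take $\omega_*$ close to, but different from, the maximum point. Then $\nabla F(\omega_*)\ne0$, the Hessian $A$ at $\omega_*$ is invertible, and no other point has the same value of $(F,\nabla F)$. Let $Q_0$ be a small cube about $\omega_*$. Then \eqref{T0} is clear.

Consider $E(\cdot+w)-E$ on $Q_0$. If $|w|$ is below a suitable constant $w_0$, its derivative in the direction of $Aw$ is at least $c|w|$. If $|w|\ge w_0$ and $Q_0$ is small enough, compactness shows that either its modulus or its derivative in some fixed direction is at least $c$ throughout $Q_0$. In each case \eqref{T1} follows.
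\end{proof}

By a \emph{branch} of a finite interval $J$ we mean one of the ordered eigenvalues of $H_{\omega,J}$, regarded as a function of $\omega$.

The next proof uses two standard facts; see \cite[Chapter~9]{b} and \cite{yc}. A semi-algebraic set has degree at most $B$ if it is defined by sign conditions on polynomials whose number times maximal degree is at most $B$. First, a set obtained from such sets by a first-order formula of bounded length has degree at most $B^C$. Second, a null set of degree $B$ in $[0,1]^d$ can be covered by $B^Ch^{1-d}$ balls of radius $h$. Here $B\ge2$, and $C$ depends only on the number of variables and on the formula.

\begin{lemma}\label{quad}
There is $c_0>0$ such that the following holds for small $r$. Let $g$ be a branch of an interval with at most $r^{-c_0}$ sites. For all $x$ outside a set of measure $r^{c_0}$, the function $g$ is within $r^{\gamma'}$ of a polynomial of degree at most two on the ball of radius $2\sqrt d\,r$ about $x$.
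\end{lemma}

\begin{proof}
Let $m=r^{-c_0}$. First consider a Jacobi matrix of size at most $m$, with off-diagonal entries $\varepsilon$, whose diagonal entries are quadratic polynomials on $\R^d$. Let $\phi$ be a constant multiple of the difference between one of its ordered eigenvalues and a quadratic polynomial, and suppose $|\phi|\le1$ on $[0,1]^d$. The eigenvalues are simple, so $\phi$ is analytic. By Sturm's theorem, the graph of an ordered eigenvalue is described by the signs of the leading principal minors. Hence $\phi$ and its derivatives of order at most three have semi-algebraic graphs of degree at most $m^C$.

If $\phi_1$ is one of these functions, then on each coordinate line it is constant or takes each value at most $m^C$ times. Thus, on the unit cube,
$$
\int_{\{|\phi_1|\le A\}}|\partial_i\phi_1|\le m^CA.
$$
Let $1/h$ be a large integer. Apply this bound and Markov's inequality to the derivatives of order $j=0,1,2$, with $A=h^{-j/10}$. We find that the set $W$ where some third derivative exceeds $h^{-3/10}$ in modulus has measure at most $m^Ch^{1/10}$. A grid cube of side $h$ that meets $W$ either lies in $W$ or meets its boundary. So these cubes also have total measure at most $m^Ch^{1/10}$. On every other grid cube, $\phi$ is within $Ch^{2.7}$ of a quadratic polynomial.

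Now suppose $g$ is within $x_i$ of a quadratic polynomial on a cube of side $h^i$. Replacing the diagonal entries of $H_{\omega,J}$ by their Taylor polynomials changes $g$ by $O(h^{i\gamma})$ on this cube. Rescale and apply the preceding paragraph. On all but a fraction $m^Ch^{1/10}$ of the subcubes of side $h^{i+1}$, we obtain a quadratic approximation with error
$$
x_{i+1}=C(h^{2.7}x_i+h^{i\gamma}).
$$
Starting from $x_1=C$, we get $x_n\le C_nh^{(n-1)\gamma}$. Fix $n$ with $\gamma(n-1)/(n+1)>\gamma'$ and choose $h^{n+1}\asymp r$. Exclude the exceptional cubes, as well as the points within $2\sqrt d\,r$ of the boundary of a cube of side $h^n$. The excluded measure is at most $nm^Ch^{1/10}+Ch$, which is less than $r^{c_0}$ if $c_0$ is small.
\end{proof}

\subsection{Scales and Barriers}

Let $r_0$ be a small dyadic number, and let $r_{k+1}$ be the largest dyadic number not exceeding $r_k^{1+\kappa/2}$. Fix $a>0$ much smaller than $\kappa^2$, $c_0$, and $1/b$. Suppressing integer parts, put
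\begin{gather*}
t_k=r_k^{2+\kappa},\qquad\eta_k=r_k^3,\qquad p_k=r_k^{2a},\\
N_k=r_k^{-a},\qquad m_k=r_k^{-a/100},\qquad\ell_k=m_k^{1/(5b)},\qquad e_k=e^{-\ell_k}.
\end{gather*}
We assume $\varepsilon\le e_0$, which determines $\lambda_0$. The notation $o(1)$ refers to $r_0\to0$. For small $r_0$, the number $e_k$ is below any fixed power of $r_k$, uniformly in $k$.

An interval $I$ with $\ell_k$ sites is a \emph{$k$-barrier} for $(\omega,E)$ if $(H_{\omega,I}-E)^{-1}$ has norm at most $2\ell_k^2$ and its entry joining the two endpoints has modulus at most $e_k$.

\begin{lemma}\label{barrier}
There is a Borel set $\mathcal E\subset\R$ with $\Leb(\R\setminus\mathcal E)=o(1)$ such that the following holds for all $k$ and $\omega$. If $\dist(E,\mathcal E)\le\ell_k^{-4}$, then every interval of length $m_k/10$ contains an interval that is a $k$-barrier for all $(\omega',E')$ with
\begin{equation}\label{near}
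|\omega'-\omega|\le\ell_k^{-4},\qquad|E'-E|\le\ell_k^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E$ consist of those $E$ for which $L(E)\ge\frac12\log\varepsilon$ and, for each $\ell=\ell_k$,
$$
\dist(E,\spec H_{0,[1,\ell]})\ge\ell^{-2},\qquad\ell^{-1}\log|\det(H_{0,[1,\ell]}-E)|\ge L(E)-1.
$$
The negative part of $L$ has integral at most $2$, so the first condition removes measure at most $4/|\log\varepsilon|$. The second removes at most $2/\ell$. The third removes at most $2\pi y$, where $y=\ell^{-1/(4b)}$; this follows from \eqref{det1} and from \eqref{area} for the eigenvalue counting measure. The sum over $k$ is $o(1)$.

For $E\in\mathcal E$, the corner entry of the resolvent has modulus $\varepsilon^{\ell-1}/|\det|\le e^{-\ell}/2$. Changing phase and energy by $O(\ell^{-4})$ changes the norm of the resolvent and the determinant by a factor at most $2$. Finally, by \eqref{dio}, every orbit segment of length $\ell_k^{4b}\ll m_k$ comes within $\ell_k^{-4}$ of the phase $0$.
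\end{proof}

Call an interval $J$ \emph{admissible} if it begins and ends with disjoint barriers of this kind. If \eqref{near} holds and $\psi$ is a unit eigenvector of $H_{\omega',J}$ with eigenvalue $E'$, then $|\psi|\le e_k$ at both endpoints. Hence, on the whole line,
\begin{equation}\label{adm}
\|(H_{\omega'}-E')\psi\|\le2e_k.
\end{equation}
Barriers also allow us to shorten approximate eigenvectors.

\begin{lemma}\label{cut}
Let $k,\omega,E$ be as in Lemma~\ref{barrier}, and let $N\ge m_k$. There is a family of at most $3N$ admissible intervals, each contained in $[i-m_k,i+m_k]$ for some $|i|\le N$, with the following property. Suppose \eqref{near} holds, $e_k\le t\le\ell_k^{-3}$, and $\psi$ is a unit vector supported in $[-N,N]$ with $\|(H_{\omega'}-E')\psi\|\le t$. Then one of these intervals supports a unit vector $\psi'$ with
$$
\|(H_{\omega'}-E')\psi'\|\le CN\ell_k^2t.
$$
If $\psi(0)=0$, we can take $\psi'(0)=0$.
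\end{lemma}

\begin{proof}
Choose consecutive barriers $I_j$, $j\in\Z$, none containing $0$, separated by non-empty gaps of length at most $m_k/2$. Let $J_j$ consist of $I_j$, $I_{j+1}$, and the gap between them. Keep those $j$ for which the gap meets $[-N,N]$. Let $\psi_j$ equal $\psi$ on the gap, vanish outside $J_j$, and solve $(H_{\omega'}-E')\psi_j=0$ on the two barriers.

The vector $\psi-\sum_j\psi_j$ vanishes on all gaps. On a barrier $I$ it equals $(H_{\omega',I}-E')^{-1}$ applied to the restriction of $(H_{\omega'}-E')\psi$. Its norm is thus at most $2\ell_k^2t\le1/2$, and some $\psi_j$ has norm at least $1/(6N)$. At the two barrier sites adjacent to the gap of $J_j$, the neighboring pieces $\psi_{j\pm1}$ have modulus at most $e_k$. So $|\psi-\psi_j|\le2\ell_k^2t+e_k$ there. Also $|\psi_j|\le e_k$ at the endpoints of $J_j$. Hence $\|(H_{\omega'}-E')\psi_j\|\le C\ell_k^2t$, and we normalize $\psi_j$.
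\end{proof}

\subsection{Construction of the Eigenvalue}

Let $\Gamma_k(\omega,E)$ be the minimum of $\|(H_\omega-E)\psi\|$ over unit vectors supported in $[-N_k,N_k]\setminus\{0\}$. It is uniformly Lipschitz in $(\omega,E)$. We will use the following uniqueness property.

\begin{itemize}
\item[(U)] Suppose $\Gamma_k(\omega,E)\ge\eta_k/2$. Let $\psi,\psi'$ be unit vectors supported in $[-N_k,N_k]$ whose images under $H_\omega-E$ have norm at most $t$. Then the component of $\psi'$ orthogonal to $\psi$ has norm at most $6t/\eta_k$. In particular, $|\langle\psi,\psi'\rangle|\ge1/2$ if $t\le\eta_k/10$.
\end{itemize}
Indeed, if this component has norm $s>0$, then $H_\omega-E$ has norm at most $3t/s$ on the span of $\psi$ and $\psi'$. That span contains a unit vector vanishing at $0$.

We construct functions $E_k\in C^\gamma(\T^d)$ and sets $G_k\subset Q_0$. Start with $E_0=f$ and $G_0=Q_0$, and put
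\begin{equation}\label{Gk}
G_k=\{\omega\in G_{k-1}:\Gamma_k(\omega,E_{k-1}(\omega))\ge\eta_k,\ \dist(E_{k-1}(\omega),\mathcal E)\le r_k\}.
\end{equation}
Let $U_k$ be the $r_k^4$-neighborhood of $G_k$. We require that for each $\omega\in U_k$ there is a unit vector $\psi_k(\omega)$, supported in $[-N_k,N_k]$, with
\begin{equation}\label{ind1}
\|(H_\omega-E_k(\omega))\psi_k(\omega)\|\le10e_k,
\end{equation}
and that for $k\ge1$,
\begin{equation}\label{ind2}
\|E_k-E_{k-1}\|_\infty\le10e_{k-1},\qquad\|E_k-E_{k-1}\|_{C^{\gamma'}}\le r_k.
\end{equation}
For $k=0$, take $\psi_0=\delta_0$.

Let $k\ge1$, and let $x$ run through a maximal $r_k^4$-separated subset of $G_k$. Choose an interval $J_x$, admissible at level $k$ for $(x,E_{k-1}(x))$, with
$$
[-N_{k-1},N_{k-1}]\subset J_x\subset[-N_k,N_k].
$$
If $|\omega-x|<3r_k^4$, then $\omega\in U_{k-1}$ and $\Gamma_k(\omega,E_{k-1}(\omega))\ge\eta_k/2$. By \eqref{ind1} at level $k-1$, $H_{\omega,J_x}$ has an eigenvalue $g_x(\omega)$ within $10e_{k-1}$ of $E_{k-1}(\omega)$. By \eqref{adm} and (U), it has no other within $\eta_k/20$. Perturbation theory for an isolated eigenvalue gives $\|g_x\|_{C^\gamma}\le C\eta_k^{-3}$ on this ball. Where two such balls overlap, (U) shows that the two eigenvectors have inner product at least $1/2$ in modulus. Then \eqref{adm} gives $|g_x-g_{x'}|\le8e_k$.

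Take smooth $\chi_x\ge0$ supported in these balls, with $\sum\chi_x\le1$ everywhere, $\sum\chi_x=1$ on $U_k$, and $\|\chi_x\|_{C^3}\le r_k^{-C}$. Define
$$
E_k=E_{k-1}+\sum_x\chi_x(g_x-E_{k-1}).
$$
Then \eqref{ind1} and the first part of \eqref{ind2} hold. Moreover, $\|E_k\|_{C^\gamma}\le r_k^{-C}(1+\|E_{k-1}\|_{C^\gamma})$. Since $\log(1/r_k)$ grows geometrically, this gives $\|E_k\|_{C^\gamma}\le r_k^{-C'}$. Interpolation with the supremum bound proves the second part of \eqref{ind2}.

Thus $E_k$ converges in $C^{\gamma'}$ to a function $E$ with $\|E-f\|_{C^{\gamma'}}=o(1)$ and $\|E-E_k\|_\infty\le20e_k$. Lemma~\ref{trans} applies to $E$. For $k\ge1$ and $\omega\in U_k$,
\begin{equation}\label{limit}
\Gamma_k(\omega,E(\omega))\ge\eta_k/2,\qquad\|(H_\omega-E(\omega))\psi_k(\omega)\|\le30e_k.
\end{equation}
If $\omega\in\bigcap G_k$, then (U) and $\sum e_{k-1}/\eta_k<\infty$ show that $\psi_k(\omega)$ converges, after a choice of signs. The limit is a unit eigenfunction of $H_\omega$.

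\subsection{The Measure Estimate}

We must rule out persistent coincidences between $E$ and translates of arbitrary branches. For $w\in\T^d$, let $R_k(w)$ be the set of $\omega$ for which some unit vector $\psi$ supported in $[-m_k,m_k]$ obeys
$$
\|(H_{\omega+w}-E(\omega))\psi\|\le t_k.
$$
Call $w$ \emph{$k$-trivial} if $|w-n\alpha|\le r_k$ for some $|n|\le2m_k$. Partition $Q_0$ into cubes of side $r_k$, the cubes of generation $k$. Such a cube $Q$ is \emph{clean} if
$$
\Leb(Q\cap R_k(w))\le p_k\Leb Q\qquad\text{whenever $w$ is not $k$-trivial}.
$$

Let $k_0$ be the least index with $r_{k_0}\le r_1^{10}$. For $k\ge k_0$, let $j=j(k)$ be the largest index with $r_k\le r_j^{10}$. Then
\begin{equation}\label{delay}
1\le j<k,\qquad r_k^{1/10}\le r_j\le r_k^{1/20},\qquad N_j\ge3m_{k+1},\qquad60e_j\le t_{k+1}.
\end{equation}

\begin{lemma}\label{clean}
Let $k\ge k_0$. Consider the cubes of generation $k+1$ that meet $G_k$ and lie in a clean cube of generation $k$, but are not clean. Their total measure is at most $r_k^{c_0/2}$.
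\end{lemma}

\begin{proof}
Write $r=r_k$ and $r'=r_{k+1}$. Let $Q'$ be such a cube and $Q$ its parent. There is $w$, not $(k+1)$-trivial, for which $Z=Q'\cap R_{k+1}(w)$ has measure greater than $p_{k+1}\Leb Q'$.

We first show that
\begin{equation}\label{far}
|w-n\alpha|>r\qquad\text{for all }|n|\le2m_{k+1}.
\end{equation}
Otherwise some $w'=w-n\alpha$ obeys $r'<|w'|\le r$. For $\omega\in Z$ we have $\omega+w'\in U_j$, and there is a unit vector $\psi$ supported in $[-3m_{k+1},3m_{k+1}]$ with $\|(H_{\omega+w'}-E(\omega))\psi\|\le t_{k+1}$. Since $|E(\omega+w')-E(\omega)|\le Cr\ll\eta_j$, property (U) and \eqref{limit} give $|\langle\psi,\psi_j(\omega+w')\rangle|\ge1/2$. Therefore
$$
|E(\omega+w')-E(\omega)|\le2(t_{k+1}+30e_j)\le3t_{k+1}.
$$
By \eqref{T1}, $\Leb Z\le C(r')^\kappa\Leb Q'$, a contradiction.

Next choose $\omega_0\in Q'\cap G_k$ and apply Lemma~\ref{cut} at level $k$ to $(\omega_0+w,E(\omega_0))$, with $N=m_{k+1}$. For each $\omega\in Z$, one of the resulting intervals $J$ is such that $H_{\omega+w,J}$ has an eigenvalue within
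$$
t'=Cm_{k+1}\ell_k^2t_{k+1}
$$
of $E(\omega)$. The same interval and the same ordered eigenvalue work on a subset $Z'\subset Z$ with
$$
\Leb Z'\ge p'\Leb Q',\qquad p'=p_{k+1}/(Cm_{k+1}^2).
$$
Translate this interval into $[-m_k,m_k]$. We obtain a branch $g$ of a subinterval of $[-m_k,m_k]$, and $\bar w=w+i\alpha$ with $|i|\le m_{k+1}$, such that
\begin{equation}\label{match}
|g(\omega+\bar w)-E(\omega)|\le t'\qquad\text{on }Z'.
\end{equation}
By \eqref{far}, $\bar w$ is not $k$-trivial. Note that $t'\le r^{-a}t_{k+1}$ and $p'\ge r^{3a}$.

Let $W_g$ be the union of the grid cubes of side $r'$ that contain a point $x$ such that $g$ is not within $r^{\gamma'}$ of any quadratic polynomial on the ball of radius $\sqrt d\,r$ about $x$. Every point of $W_g$ is exceptional in Lemma~\ref{quad}, so $\Leb W_g\le r^{c_0}$. We claim that
\begin{equation}\label{inW}
Z'+\bar w\subset W_g.
\end{equation}
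If not, then $g(\cdot+\bar w)-E$ is within $Cr^{\gamma'}$ of a quadratic polynomial on all of $Q$. By the Remez inequality \cite{brg}, a quadratic polynomial bounded by $1$ on a subset of $Q'$ of relative measure $p'$ is bounded by $C(p')^{-2}$ on $Q'$. It is then bounded by $C(p')^{-2}(r/r')^2$ on $Q$. So \eqref{match} implies that throughout $Q$,
$$
|g(\cdot+\bar w)-E|\le C(p')^{-2}(r/r')^2(t'+r^{\gamma'})\le Ct_k\big(r^{\kappa^2/2-7a}+r^{\kappa-6a}\big)\le t_k/2.
$$
This is where it matters that the exponent in $t_k$ exceeds $2$. By \eqref{adm} we get $Q\subset R_k(\bar w)$, although $Q$ is clean. This proves \eqref{inW}.

It remains to count the cubes $Q'$. Assign to each its branch $g$, the set $X=Z'+\bar w$, and a grid cube $P\subset W_g$ of side $r'$ that meets $X$. Then $X$ lies in the tripled cube $3P$. Suppose $Q_1'$ and $Q_2'$ are assigned the same pair $(g,P)$, and their centers are at least $10\sqrt d\,r'$ apart. Then $|\bar w_1-\bar w_2|\ge r'$. By \eqref{match}, $|E(x-\bar w_1)-E(x-\bar w_2)|\le2t'$ on $X_1\cap X_2$. So \eqref{T1} gives
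$$
\Leb(X_1\cap X_2)\le Ct'(r')^{d-2}\le r^{\kappa/2}(r')^d.
$$
For $n$ such pairwise separated cubes, inclusion--exclusion in $3P$ yields $np'-n^2r^{\kappa/2}\le3^d$. This is false for $n=\lceil2\cdot3^d/p'\rceil$. Hence each pair $(g,P)$ is assigned to at most $C/p'$ cubes. There are at most $Cm_k^3$ branches $g$, so the total measure is at most $Cm_k^3r^{c_0}/p'\le r^{c_0/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
We show that $\bigcap G_k$ fills $Q_0$ up to measure $o(1)$. By \eqref{T0}, $E(\omega)\in\mathcal E$ outside a subset of $Q_0$ of measure $o(1)$. By \eqref{Gk}, a point $\omega\in G_{k-1}$ with $E(\omega)\in\mathcal E$ lies in $G_k$ provided that
\begin{equation}\label{nr}
\Gamma_k(\omega,E(\omega))\ge2\eta_k.
\end{equation}

For $k\le k_0$, both $\varepsilon$ and $\|E-f\|_\infty$ are much smaller than $\eta_k$. So failure of \eqref{nr} implies $|f(\omega+n\alpha)-f(\omega)|\le3\eta_k$ for some $0<|n|\le N_k$. By \eqref{dio} and \eqref{T1}, this happens on a subset of $Q_0$ of measure at most $CN_k^{b+1}\eta_k\le r_k$. Similarly, $\omega\in R_k(w)$ implies $|f(\omega+w+n\alpha)-f(\omega)|\le2t_k$ for some $|n|\le m_k$. If $w$ is not $k$-trivial, \eqref{T1} bounds the fraction of such $\omega$ in a cube of generation $k$ by $Cm_kr_k^\kappa\le p_k$. Thus all cubes of generation $k_0$ are clean.

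Now let $k>k_0$, and suppose \eqref{nr} fails at some $\omega\in G_{k-1}$. Lemma~\ref{cut} gives a unit vector $\psi'$ with $\psi'(0)=0$, supported in $[i-m_k,i+m_k]$ for some $|i|\le N_k$, such that
$$
\|(H_\omega-E(\omega))\psi'\|\le CN_k\ell_k^2\eta_k\le t_k.
$$
By \eqref{delay} and \eqref{limit} at level $j(k)$, we must have $|i|>2m_k$. Then $\omega\in R_k(i\alpha)$, and $i\alpha$ is not $k$-trivial by \eqref{dio}. Consequently, the points of $G_{k-1}$ that lie in clean cubes of generation $k$ and violate \eqref{nr} have measure at most $2N_kp_k\le2r_k^a$.

Remove from $Q_0$ all these exceptional sets, together with the cubes in Lemma~\ref{clean} for every $k\ge k_0$. The removed measure is $o(1)$. A remaining point $\omega$ lies in $G_{k_0}$ and in a clean cube of generation $k_0$. If it lies in $G_k$ and in a clean cube of generation $k$, then its cube of generation $k+1$ is clean, and hence $\omega\in G_{k+1}$. By induction, $\omega\in\bigcap G_k$.

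For small $r_0$, the operator $H_\omega$ thus has an eigenvalue for a set of phases of positive measure. Having an eigenvalue is invariant under $\omega\mapsto\omega+\alpha$, so ergodicity completes the proof.
\end{proof}

\section{Further Results and Comments}\label{secfrc}

\subsection{Gordon Potentials}

A bounded sequence $V$ is a Gordon potential if, for some $q_k\to\infty$, we have $|V(n)-V(n\pm q_k)|\le k^{-q_k}$ for $1\le n\le q_k$. In \cite{bd}, eigenvalues are excluded by verifying this property. For $\gamma\ge1$ it fails generically.

\begin{prop}\label{nogordon}
Suppose $f\in C^1(\T^d)$ is not invariant under any non-zero translation, as is the case when $f$ has a unique maximum point. Then $f(\omega+n\alpha)$ is not a Gordon potential for any $\omega$.
\end{prop}

\begin{proof}
The functions $(f(\cdot+w)-f)/|w|$, $w\ne0$, form a precompact subset of $C(\T^d)$. Its closure contains only these functions and directional derivatives of $f$, none of which vanishes identically. Long orbit segments are uniformly dense. Hence, for large $q$ and all $\omega$,
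$$
\max_{1\le n\le q}|f(\omega+(n+q)\alpha)-f(\omega+n\alpha)|\ge c|q\alpha|\ge cq^{-b}.\qedhere
$$
\end{proof}

\subsection{Other Function Spaces}

The sets in Proposition~\ref{denseprop} are open in the uniform topology. By mollification, they therefore contain smooth functions that approximate any given smooth function in $C^\gamma$, for each $\gamma<2$. It follows that Theorem~\ref{main1} also holds in the Fr\'echet space $\bigcap_{\gamma<2}C^\gamma(\T^d)$. Theorem~\ref{main2} shows that its conclusion fails in $C^k(\T^d)$ for $3\le k\le\infty$.

\subsection{Some Open Points}

Neither proof covers $\gamma=2$. Theorem~\ref{main1} uses the density of smooth functions, so it makes no claim about genericity in the full H\"older space $C^\gamma$ when $\gamma$ is not an integer. It also does not decide between singular and absolutely continuous spectrum; in the uniform topology, the latter is generically absent \cite{ad}. Finally, Theorem~\ref{main2} gives point spectrum but does not assert that it is pure. It would be interesting to know whether pure point spectrum is generic at large coupling for $\gamma>2$.

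\begin{thebibliography}{99}

\bibitem{ad} A.~Avila, D.~Damanik, Generic singular spectrum for ergodic Schr\"odinger operators, \emph{Duke Math. J.} \textbf{130} (2005).

\bibitem{ad2} A.~Avila, D.~Damanik, Dense phenomena for ergodic Schr\"odinger operators: I. Spectrum, integrated density of states, and Lyapunov exponent, arXiv:2506.14259.

\bibitem{as} J.~Avron, B.~Simon, Singular continuous spectrum for a class of almost periodic Jacobi matrices, \emph{Bull. Amer. Math. Soc.} \textbf{6} (1982).

\bibitem{bd} M.~Boshernitzan, D.~Damanik, Generic continuous spectrum for ergodic Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{283} (2008).

\bibitem{b} J.~Bourgain, \emph{Green's Function Estimates for Lattice Schr\"odinger Operators and Applications}, Princeton University Press, 2005.

\bibitem{bg} J.~Bourgain, M.~Goldstein, On nonperturbative localization with quasi-periodic potential, \emph{Ann. of Math.} \textbf{152} (2000).

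\bibitem{brg} Yu.~Brudnyi, M.~Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} \textbf{7} (1973).

\bibitem{csz} H.~Cao, Y.~Shi, Z.~Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.

\bibitem{ch} J.~Chan, Method of variations of potential of quasi-periodic Schr\"odinger equations, \emph{Geom. Funct. Anal.} \textbf{17} (2008).

\bibitem{cgs} J.~Chan, M.~Goldstein, W.~Schlag, On non-perturbative Anderson localization for $C^\alpha$ potentials generated by shifts and skew-shifts, arXiv:math/0607302.

\bibitem{chu} V.~Chulaevsky, Anderson localization for generic deterministic operators, \emph{J. Funct. Anal.} \textbf{262} (2012).

\bibitem{cs} V.~Chulaevsky, Ya.~Sinai, Anderson localization for the 1-D discrete Schr\"odinger operator with two-frequency potential, \emph{Comm. Math. Phys.} \textbf{125} (1989).

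\bibitem{d} D.~Damanik, Lyapunov exponents and spectral analysis of ergodic Schr\"odinger operators: a survey of Kotani theory and its applications, \emph{Proc. Sympos. Pure Math.} \textbf{76}, Part 2 (2007).

\bibitem{e} L.~H.~Eliasson, Discrete one-dimensional quasi-periodic Schr\"odinger operators with pure point spectrum, \emph{Acta Math.} \textbf{179} (1997).

\bibitem{fv} Y.~Forman, T.~VandenBoom, Localization and Cantor spectrum for quasiperiodic discrete Schr\"odinger operators with asymmetric, smooth, cosine-like sampling functions, arXiv:2107.05461.

\bibitem{fsw} J.~Fr\"ohlich, T.~Spencer, P.~Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{132} (1990).

\bibitem{g} A.~Gordon, On the point spectrum of the one-dimensional Schr\"odinger operator, \emph{Uspekhi Mat. Nauk} \textbf{31} (1976).

\bibitem{hy} R.~Han, F.~Yang, Generic continuous spectrum for multi-dimensional quasiperiodic Schr\"odinger operators with rough potentials, \emph{J. Spectr. Theory} \textbf{8} (2018).

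\bibitem{js} S.~Jitomirskaya, B.~Simon, Operators with singular continuous spectrum, III. Almost periodic Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{165} (1994).

\bibitem{ka} R.~Kaufman, On Hausdorff dimension of projections, \emph{Mathematika} \textbf{15} (1968).

\bibitem{kl} S.~Klein, Localization for quasiperiodic Schr\"odinger operators with multivariable Gevrey potential functions, \emph{J. Spectr. Theory} \textbf{4} (2014).

\bibitem{k} S.~Kotani, Generalized Floquet theory for stationary Schr\"odinger operators in one dimension, \emph{Chaos Solitons Fractals} \textbf{8} (1997).

\bibitem{si} Ya.~Sinai, Anderson localization for one-dimensional difference Schr\"odinger operator with quasiperiodic potential, \emph{J. Statist. Phys.} \textbf{46} (1987).

\bibitem{w} F.~Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} \textbf{44} (1981).

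\bibitem{yc} Y.~Yomdin, G.~Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. \textbf{1834}, Springer, 2004.

\end{thebibliography}

\end{document}
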